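\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
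\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title[Torsion cohomology in large weight]{The torsion cohomology of cocompact arithmetic groups in large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the M\"uller--Pfaff conjecture on the growth of torsion in the weight aspect for the cocompact lattices of $\SL_3(\RR)$ defined by Hermitian forms, with a power saving error term. For the standard cocompact lattices of $\SL_k(\RR)$ and $\Spin(p,q)$, we prove that the torsion is negligible in all degrees up to the real rank. The proof uses the building over a quadratic extension, and the near independence of weight spaces of distinct tori modulo primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $F$ be a totally real field of degree $d\geq 2$ with a chosen real place $v_0$. Let $G$ be a simply connected, absolutely almost simple group over $F$ which is compact at all real places except $v_0$. A torsion-free arithmetic subgroup $\Gamma\subset G(F)$ is then a cocompact lattice in $G(F_{v_0})$. We write $X$ for the associated locally symmetric manifold and $n$ for its dimension.

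Over a large enough Galois number field $K$, the group $\Res_{F/\QQ}G$ becomes a product of $d$ split groups $G_\sigma$. Fix a nonzero dominant weight $\lambda_\sigma$ of each factor. For $m\geq1$, let $V_m$ be the irreducible representation over $K$ of highest weight $(m\lambda_\sigma)_\sigma$, and let $M_m\subset V_m$ be any $\Gamma$-stable $\cO_K$-lattice. Its rank over $\ZZ$ is denoted by $\rk M_m$.

Suppose that $G(F_{v_0})$ is $\SL_3(\RR)$, or $\Spin(p,q)$ with $pq$ odd, and that no $\lambda_\sigma$ is fixed by the Cartan involution. Then the groups $H^j(\Gamma,M_m)$ are finite, and analytic torsion shows that the alternating sum of the numbers $\log|H^j(\Gamma,M_m)|$ has order $m\rk M_m$. The conjecture of M\"uller and Pfaff \cite{MP14} says that a single degree is responsible for this growth:
\begin{equation}\label{conj}
\lim_{m\to\infty}\frac{\log|H^j(\Gamma,M_m)|}{m\rk M_m}=
\begin{cases}
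c\cdot\vol(X) & j=\frac{n+1}{2},\\
0 & \text{otherwise},
\end{cases}
\end{equation}
where $c>0$ is determined by the $L^2$-torsion. They state it for the lattices and weights that they construct, and we use the name for the same assertion about any cocompact arithmetic lattice. The model is the theorem of Marshall and M\"uller \cite{MM13} for hyperbolic $3$-manifolds, where the other degrees are controlled by invariants and coinvariants. We know of no earlier case of \eqref{conj} in higher rank.

Let $E/F$ be a quadratic extension in which $v_0$ splits and all other real places become complex.

\begin{thm}\label{intro 1}
Let $G=\SU(h)$, where $h$ is a Hermitian form on $E^3$ which is definite at the complex places, so that $G(F_{v_0})=\SL_3(\RR)$. Assume that no $\lambda_\sigma$ is self-dual. There is $\delta>0$ such that, as $m\to\infty$,
\begin{align*}
\log|H^3(\Gamma,M_m)|&=c\cdot\vol(X)\,m\rk M_m+O(m^{1-\delta}\rk M_m),\\
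\log|H^j(\Gamma,M_m)|&=O(m^{1-\delta}\rk M_m)\qquad\text{for }j\neq3.
\end{align*}
Here $c=\frac1d\sum_\sigma c(\lambda_\sigma)>0$, with $c(\lambda)$ the $L^2$-torsion constant of \eqref{MP asymptotic}. In particular \eqref{conj} holds.
\end{thm}

An example is $F=\QQ(\sqrt2)$, $E=\QQ(\sqrt[4]2)$ and $h=x_1\bar x_1+x_2\bar x_2+x_3\bar x_3$. We deduce Thm \ref{intro 1} from the following bound, which needs no hypothesis on the Cartan involution.

\begin{thm}\label{intro 2}
Let $G$ be any group as in the first paragraph, and suppose that its rank $r$ over $E$ is at least $2$. There is $\delta>0$ such that
\[
\log|H^j(\Gamma,M_m)_{\tors}|\ll m^{1-\delta}\rk M_m
\qquad\text{for }j\leq r\text{ and for }j\geq n+1-r .
\]
\end{thm}

In the two main examples $r$ is the real rank of $G(F_{v_0})$. Hermitian forms on $E^k$ give cocompact lattices in $\SL_k(\RR)$ with $r=k-1$. If $a\in F$ is positive at $v_0$ and negative at the other real places, the form
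\[
x_1^2+\dots+x_p^2-a(y_1^2+\dots+y_q^2),\qquad p+q\geq5,
\]
and the field $E=F(\sqrt a)$ give cocompact lattices in $\Spin(p,q)$ with $r=\min(p,q)$.

We do not prove \eqref{conj} in general. For $\Spin(p,q)$ the degrees $r<j\leq n-r$ are not covered. Neither are the lattices of $\SL_3(\RR)$ coming from cubic division algebras, which are the ones used for that group in \cite{MP14}. Such an algebra stays a division algebra over every quadratic extension, so our method does not apply.

We now outline the proof of Thm \ref{intro 2}. The group $\Gamma$ acts on the spherical building of $G(E)$. The stabilizer of a vertex $P$ has a central element $\gamma_P$ of infinite order, lying in a one-dimensional torus $Z_P$. In \S\ref{Koszul} we show that, up to a negligible index, the torsion in degrees $\leq r$ comes from cocycles whose values are sums of elements almost fixed by the various $\gamma_P$. This alone saves nothing, since the torsion of the cokernel of $\gamma_P-1$ already has logarithmic size $m\rk M_m$.

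The saving comes from working one prime at a time. In \S\ref{units} we show that it suffices to treat prime powers modulo which only a few weights of $Z_P$ are trivial on $\gamma_P$. In \S\ref{relations} we show that a few weight spaces of distinct tori are almost linearly independent, uniformly in the prime. Most cocycles therefore lift to the direct sum of these weight spaces. That sum is induced from subgroups of large codimension, so it has no cohomology in low degrees (\S\ref{torsion}).

The relation between torsion growth and $L^2$-torsion was developed by Bergeron and Venkatesh \cite{BV13} in the level aspect. The asymptotics of analytic torsion in the weight aspect, in the generality needed here, are due to Bismut--Ma--Zhang \cite{BMZ17} and M\"uller--Pfaff \cite{MP13}. In the level aspect, Ab\'ert--Gelander--Nikolov \cite{AGN17} bound the torsion in $H_1$ using chains of commuting elements. Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG25} treat higher degrees for non-uniform lattices using the rational Tits building. We take the idea of acting on a building from them. Our groups have no rational parabolic subgroups, and the central tori $Z_P$ replace their unipotent radicals. The shifting of weights in \S\ref{relations} is the device used in the theory of weight modules, as in \cite{Fer90}. The congruence subgroup property is not used.

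\section{Notation}\label{Notation}

We keep the hypotheses of Thm \ref{intro 2}. Extending scalars multiplies both sides of that bound by the same number, so we may assume that $K$ contains $E$. For each embedding of $F$ in $K$ we choose one extension $\sigma:E\to K$, and call the set of these $\Sigma$. Put
\[
\cO=\cO_K,\quad \fg=\bigoplus_{\sigma\in\Sigma}\Lie G_\sigma,\quad V=V_m=\bigotimes_{\sigma\in\Sigma} V_\sigma,\quad M=M_m,\quad D=\dim_KV .
\]
The letter $\fq$ denotes a prime of $\cO$ and $p$ its residue characteristic. We call $\fq$ \emph{large} if $p>C_0m$, and \emph{small} otherwise. The constant $C_0$ will be enlarged finitely many times. Neither $C_0$ nor any implied constant depends on $m$, $M$ or $\fq$.

A maximal torus of $G_\sigma$ acts with finite kernel on each flag variety of positive dimension, and a torus acting with finite kernel has an orbit of full dimension. Hence these flag varieties have dimension at least $r$.

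Let $\cF_\sigma$ be the flag variety attached to $\lambda_\sigma$, and $f_\sigma\geq2$ its dimension. Then $V_\sigma$ is the space of sections of the $m$-th power of a fixed ample line bundle on $\cF_\sigma$, and $\dim V_\sigma\asymp m^{f_\sigma}$. Given a split maximal torus, restriction to a big cell stable under it gives an embedding
\begin{equation}\label{model}
V_\sigma\subset K[x_1,\dots,x_{f_\sigma}]_{\leq Cm}.
\end{equation}
The monomials are weight vectors. An element of $\Lie G_\sigma$ acts by a first order differential operator, whose symbol is the corresponding vector field. The same description holds for the sections modulo $\fq$, outside a finite set of primes independent of $m$.

The manifold $X$ is closed, orientable and aspherical. We fix a resolution $C_\bullet$ of $\ZZ$ by finitely generated free $\ZZ\Gamma$-modules, and a basis of each $C_i$. The \emph{values} of a cochain in $\Hom_\Gamma(C_i,-)$ are its values on this basis. We refer to \cite{Bro82} for group cohomology and to \cite{PR94} for arithmetic groups.

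\section{Tori attached to the building}\label{tori}

Let $\Delta$ be the spherical building of $G(E)$. Its vertices are the maximal proper $E$-parabolic subgroups. A simplex $\tau$ corresponds to the intersection $P_\tau$ of its vertices. The stabilizer $\Gamma_\tau$ fixes each vertex of $\tau$. A bar denotes conjugation for $E/F$.

Since $G$ is compact at some real place, it is anisotropic over $F$. In particular all its connected $F$-subgroups are reductive.

\begin{lem}\label{opposite}
\begin{enumerate}
\item The groups $P_\tau$ and $\overline P_\tau$ are opposite. Their intersection $L_\tau$ is defined over $F$, and $\Gamma_\tau=\Gamma\cap L_\tau(F)$.
\item For a vertex $P$, the maximal $E$-split central torus $Z_P$ of $L_P$ is one-dimensional and defined over $F$. Let $\omega_P$ be the generator of its cocharacter group which is positive on the unipotent radical of $P$. Then $\bar\omega_P=-\omega_P$.
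\item If $P\neq P'$ are vertices of $\tau$, then $\omega_P$ and $\omega_{P'}$ are linearly independent central cocharacters of $L_\tau$.
\item The normalizer of $Z_P$ in $\Gamma$ has cohomological dimension at most $n-r$.
\end{enumerate}
\end{lem}

\begin{proof}
The intersection $P_\tau\cap\overline P_\tau$ is connected and defined over $F$, hence reductive. Its roots with respect to a common maximal torus therefore form a symmetric set. So no root of the unipotent radical of one group is a root of the other, which means that they are opposite. An element of $G(F)$ lying in $P_\tau$ also lies in $\overline P_\tau$. This proves (1).

The torus $Z_P$ is one-dimensional because $P$ is maximal, and it is stable under conjugation. It is not $F$-split, and this gives (2).

The group $L_\tau$ contains a maximal torus of $L_P$, and so contains $Z_P$ in its centre. If $\omega_P$ and $\omega_{P'}$ were proportional, $P'$ would be equal or opposite to $P$. Neither is possible for adjacent vertices, and (3) follows.

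As $v_0$ splits in $E$, we may regard $P$ as a parabolic subgroup of $G(F_{v_0})$. By the Iwasawa decomposition, the symmetric space of $L_P(F_{v_0})$, Euclidean factor included, has dimension $n-\dim G/P\leq n-r$. The group $\Gamma_P$ acts freely and properly on it. The normalizer of $Z_P$ in $\Gamma$ is torsion-free and contains $\Gamma_P$ with index at most $2$, so it has the same cohomological dimension.
\end{proof}

We write $H_{P,\sigma}\in\Lie G_\sigma$ for the derivative of the cocharacter $\sigma(\omega_P)$.

\begin{lem}\label{vector fields}
If $Z_P\neq Z_{P'}$, the vector fields of $H_{P,\sigma}$ and $H_{P',\sigma}$ are linearly independent at the generic point of $\cF_\sigma$.
\end{lem}

\begin{proof}
Suppose not. The $F$-subgroup $J$ generated by $Z_P$ and $Z_{P'}$ is connected and reductive. Its Lie algebra is generated by those of the two tori. Brackets of generically proportional vector fields are again proportional to them, so all orbits of $J$ on $\cF_\sigma$ have dimension at most one. As $J$ acts with finite kernel, it has absolute rank one. It contains two distinct one-dimensional tori, so it is of type $A_1$.

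We work over an algebraic closure. At a fixed point of $J$, the action is formally linearizable, so the tangent representation has orbits of dimension at most one. Such a representation of $\SL_2$ is trivial. Then $J$ would act trivially on $\cF_\sigma$, which is false. Hence every stabilizer is a Borel subgroup, and $x\mapsto\Lie J_x$ is a surjective morphism $\cF_\sigma\to\mathbb P^1$.

By Blanchard's lemma \cite[\S7.2]{Bri17}, an action of a connected group descends along any proper morphism $f$ with $f_*\cO=\cO$. So $G_\sigma$ acts transitively on the Stein factorization of our morphism, which is then a flag variety of dimension one. This contradicts $r\geq2$.
\end{proof}

By the Solomon--Tits theorem, $\Delta$ is $(r-2)$-connected. The augmented complex $C_\bullet\otimes C_\bullet(\Delta)\to\ZZ$ is thus exact in degrees $\leq r-2$. So there is a $\Gamma$-equivariant chain map lifting the identity of $\ZZ$,
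\begin{equation}\label{section}
\phi:C_{\leq r-1}\longrightarrow C_\bullet\otimes C_\bullet(\Delta).
\end{equation}
The images of the basis elements involve only finitely many simplices. Let $S$ be the finite set of their vertices, and $Y\subset\Delta$ the subcomplex formed by their $\Gamma$-translates and faces. It has finitely many $\Gamma$-orbits of simplices. From now on all vertices and simplices belong to $Y$.

\section{Weight spaces and lattices}\label{weights}

For a vertex $P$ and $\mu=(\mu_\sigma)\in\ZZ^\Sigma$, let $V_{P,\mu}\subset V$ be the subspace on which each $H_{P,\sigma}$ acts by $\mu_\sigma$. Fix $C_1$ such that all weights that occur lie in the box
\[
\cB=\{\mu\in\ZZ^\Sigma:\ |\mu|\leq C_1m\},
\]
where $|\cdot|$ is the supremum norm.

\begin{lem}\label{multiplicity}
We have $\dim V_{P,\mu}\ll D/m^d$. If $P$ and $P'$ are adjacent, then $\dim(V_{P,\mu}\cap V_{P',\mu'})\ll D/m^{2d}$.
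\end{lem}

\begin{proof}
Use \eqref{model} for a maximal torus containing the cocharacters involved. This torus acts on the big cell with finite kernel. Prescribing the weight therefore imposes one, respectively two, independent linear conditions on the exponent of a monomial. Take the product over $\sigma$.
\end{proof}

\begin{lem}\label{large primes}
Let $\fq$ be large. Then $M_\fq=M\otimes_\cO\cO_\fq$ is homothetic to the Weyl lattice, and $M/\fq M=\bigotimes_\sigma\Mbar_\sigma$, where $\Mbar_\sigma$ is the space of sections modulo $\fq$ of the line bundle defining $V_\sigma$. For each vertex $P$, the lattice $M_\fq$ is the direct sum of its weight spaces for $\omega_P$.
\end{lem}

\begin{proof}
Spread $\Res_{F/\QQ}G$ out to a semisimple group scheme $\mathbf G$ away from finitely many primes. By strong approximation, $\Gamma\to\mathbf G(\FF_p)$ is onto for almost all $p$.

If $C_0$ is big enough, the highest weight lies in the lowest alcove. The Weyl module modulo $\fq$ is then irreducible and equal to the space of sections \cite[II.5.6]{Jan03}. Its highest weight is $p$-restricted, so it remains irreducible under $\mathbf G(\FF_p)$ \cite[\S13]{Ste68}. Hence all $\Gamma$-stable lattices are homothetic at $\fq$. Finally, the cocharacters $\omega_P$ form finitely many $\Gamma$-orbits, so they extend over $\cO_\fq$ for almost all $\fq$.
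\end{proof}

The next lemma handles the weight $\mu=0$, at all primes at once.

\begin{lem}\label{zero weight}
Fix vertices $P_1,\dots,P_a$ and a matrix over $\ZZ\Gamma$, which defines a map $\Psi:M^a\to M^b$. Put $L=\bigoplus_{k}(M\cap V_{P_k,0})$. Then
\[
\log|(M^b/\Psi L)_{\tors}|\ll D .
\]
\end{lem}

\begin{proof}
Fix a $\QQ$-basis $\{X_i\}$ of $\Lie\Res_{F/\QQ}G$. It is also a $K$-basis of $\fg$. We first find an integer $N\geq1$ with $\log N\ll m$ and $NX_iM\subset M$ for all $i$.

At large primes $X_i$ preserves $M_\fq$, by Lem \ref{large primes}. Consider a small prime. By strong approximation there is $\kappa$, independent of $p$, such that $g=\exp(p^{\kappa}X_i)$ lies in the $p$-adic closure of $\Gamma$. We may also assume that $p^{\kappa-2}X_i$ lies in the Chevalley lattice at $\fq$. Then $g$ preserves $M_\fq$, its eigenvalues are $\equiv1\pmod p$, and $\log g=p^\kappa X_i$ on $M_\fq[1/p]$.

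By Cayley--Hamilton, $(g-1)^D\in p\End(M_\fq)$. The $k$-th term of the logarithm series therefore has valuation at least
\[
\lfloor k/D\rfloor-\log_pk\geq-\log_pD .
\]
So $p^{\kappa+\lfloor\log_pD\rfloor}X_i$ preserves $M_\fq$. Let $N$ be the product of these powers over $p\leq C_0m$. Since $\log D\ll\log(2m)$, Chebyshev's bounds give $\log N\ll m$.

Give $V\otimes_\QQ\RR$ a Euclidean norm which, at each infinite place of $K$, is invariant under a fixed compact form. A fixed element of $\Gamma$ has operator norm $e^{O(m)}$, and a fixed element of $\fg$ has operator norm $O(m)$. Scale the norm so that a shortest nonzero vector $x\in M$ has length one.

One reaches a highest weight vector from $x$ by $O(m)$ raising operators, and then spans $V$ using $O(m)$ lowering operators. So $V$ is spanned over $K$ by the vectors $(NX_{i_1})\cdots(NX_{i_k})x$ with $k\ll m$. These lie in $M$ and have length $e^{O(m^2)}$. Now apply
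\[
\prod_{\sigma}\ \prod_{0<|c|\leq C_1m}N'(H_{P_k,\sigma}-c),
\]
where $N'$ is a suitable bounded multiple of $N$, and multiply by a $\ZZ$-basis of $\cO$. It follows that $L\otimes\QQ$ is spanned by vectors of $L$ of length $e^{O(m^2)}$. The same then holds for $\Psi L$.

Let $s\ll D/m^d$ be the rank of $\Psi L$. By Hadamard's inequality its covolume is at most $e^{O(sm^2)}$. By Minkowski's theorem its saturation in $M^b$ has covolume at least $s^{-s/2}$. The index of one in the other is therefore $e^{O(sm^2)}$, and $sm^2\ll D$ because $d\geq2$.
\end{proof}

\section{Some statements on units}\label{units}

The field $E$ has two real places and $d-1$ complex places. By Dirichlet's theorem there is a unit $u\in\cO_E^\times$ of infinite order with $u\bar u=1$. By Lem \ref{opposite}(2), the element
\[
\gamma_P=\omega_P(u)
\]
lies in $G(F)$. Its eigenvalues are units, so some power of it lies in $\Gamma$. Replacing $u$ by a power, we assume that $\gamma_P\in\Gamma$ for all vertices $P$ of $Y$.

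The element $\gamma_P$ is central in $\Gamma_\tau$ whenever $P\in\tau$. It acts on $V_{P,\mu}$ by the scalar
\[
u^\mu=\prod_{\sigma\in\Sigma}\sigma(u)^{\mu_\sigma}\in\cO^\times .
\]
The following lemma is Salem's \cite{Sal63}.

\begin{lem}\label{Salem}
If $\mu\neq0$, then $u^\mu\neq1$.
\end{lem}

\begin{proof}
The unit $u$ has absolute value one at the complex places of $E$. It is not a root of unity, so it has absolute value different from one at the two real places. Suppose $\mu_\sigma\neq0$, and embed $K$ in $\CC$ so that $\sigma$ lies over $v_0$. Then $|u^\mu|=|\sigma(u)|^{\mu_\sigma}\neq1$.
\end{proof}

For a prime power $\fq^e$ with $e\geq1$, put
\[
\nu(\fq^e)=\#\{\mu\in\cB\setminus\{0\}:\ u^\mu\equiv1\bmod\fq^e\}.
\]
This is a non-increasing function of $e$. Let $e(\fq)$ be the number of $e\geq1$ with $\nu(\fq^e)\geq1$. For $\mu\neq0$ we have $\log|\Nm(u^\mu-1)|\ll|\mu|$, so
\begin{equation}\label{exponent}
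e(\fq)\log\Nm\fq\ll m .
\end{equation}

\begin{lem}\label{counting}
For every integer $t\geq1$, the following bounds hold for sums over prime powers:
\begin{gather}
\sum_{\nu(\fq^e)\geq t}\log\Nm\fq\ll m^{d+1}t^{-1-1/d},\label{count0}\\
\sum_{\nu(\fq^e)\geq t}\nu(\fq^e)\log\Nm\fq\ll m^{d+1}t^{-1/d},\label{count1}\\
\sum\nu(\fq^e)^2\log\Nm\fq\ll m^{2d}.\label{count2}
\end{gather}
\end{lem}

\begin{proof}
The $\mu$ with $u^\mu\equiv1\bmod\fq^e$ form a subgroup of $\ZZ^\Sigma$. If $\nu(\fq^e)\geq t$, it has at least $t+1$ points in $\cB$. By the pigeonhole principle it contains some $\mu\neq0$ with $|\mu|\leq R$, where $R\ll mt^{-1/d}$. So the first sum is at most
\[
\sum_{0<|\mu|\leq R}\log|\Nm(u^\mu-1)|\ll R^{d+1}.
\]
The other two bounds follow by dyadic summation, using $\nu\ll m^d$ and $d\geq2$.
\end{proof}

\section{Linear relations between weight spaces}\label{relations}

Fix vertices $P_1,\dots,P_s$ whose tori $Z_{P_j}$ are distinct. Let $\fq$ be large, and put $k=\cO/\fq$ and $\Mbar=M/\fq M$. We write $\Mbar_{j,\mu}$ for the weight spaces of $\omega_{P_j}$.

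We enlarge $C_0$ so that two conditions hold. First, the conclusion of Lem \ref{vector fields} remains true modulo $\fq$ for these vertices. Second, the points of $\cB$ remain distinct modulo $p$, and so do the exponents occurring in \eqref{model}.

\begin{lem}\label{leading term}
Fix $\sigma$ and write $H_j=H_{P_j,\sigma}$. Let $Q$ be a product of $l$ operators of the form $H_j-c$, with $j\neq1$ and $c\in k$. The kernel of $Q$ on any eigenspace of $H_1$ in $\Mbar_\sigma$ has dimension $\ll l\,m^{f_\sigma-2}$.
\end{lem}

\begin{proof}
Use \eqref{model} modulo $\fq$, for a maximal torus containing $Z_{P_1}$, and put $\theta_i=x_i\partial/\partial x_i$. Up to an additive constant, $H_1$ is a nonzero linear form $\ell(\theta)$. The eigenspace consists of polynomials whose exponents $\beta$ all satisfy $\ell(\beta)=c_0$ in $k$, for some $c_0$.

Write $Q=\sum_{\alpha\in\ZZ^{f_\sigma}}x^\alpha b_\alpha(\theta)$, with polynomials $b_\alpha$ of degree at most $l$. Thus
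\[
Qx^\beta=\sum_\alpha b_\alpha(\beta)x^{\alpha+\beta}.
\]
The part of $Q$ of degree $l$ in $\theta$ is a product of symbols of the $H_j$ with $j\neq1$, in the commutative ring $k[x^{\pm1}][\theta]$. By Lem \ref{vector fields}, the prime element $\ell(\theta)$ divides none of these symbols. Hence some $b_\alpha$ is not divisible by $\ell-c_0$. Let $\alpha_0$ be the lexicographically largest such $\alpha$.

The terms with $\alpha>\alpha_0$ vanish on the eigenspace. So the leading exponent $\beta$ of any nonzero element of the kernel satisfies
\[
\ell(\beta)=c_0,\qquad b_{\alpha_0}(\beta)=0 .
\]
Use the first equation to eliminate one variable. The second becomes a nonzero polynomial equation of degree at most $l$ in $f_\sigma-1$ variables. By the Schwartz--Zippel bound, it has $\ll l\,m^{f_\sigma-2}$ solutions in a grid of side $O(m)$. The dimension of a space of polynomials equals the number of its leading exponents, and the lemma follows.
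\end{proof}

\begin{prop}\label{independence}
Let $\cN\subset\cB$ have at most $t$ elements, and put $\Mbar_j=\bigoplus_{\mu\in\cN}\Mbar_{j,\mu}$. Then
\[
\dim_k\ker\Big(\bigoplus_{j=1}^s\Mbar_j\longrightarrow\Mbar\Big)\ll t^{s+1}D/m^{d+1}.
\]
\end{prop}

\begin{proof}
We may assume $s\geq2$. Let $(y_j)$ lie in the kernel, and let $y_{1,\mu}$ be the component of $y_1$ of weight $\mu\in\cN$. By symmetry, it suffices to show that $y_{1,\mu}$ lies in a subspace of dimension $\ll t^sD/m^{d+1}$ which does not depend on $(y_j)$.

For each $\mu'\in\cN\setminus\{\mu\}$ choose $\sigma'$ with $\mu'_{\sigma'}\neq\mu_{\sigma'}$. Let $R$ be the product of the operators $H_{P_1,\sigma'}-\mu'_{\sigma'}$. It has degree less than $t$ in the enveloping algebra, and $Ry_1$ is $y_{1,\mu}$ times a nonzero scalar.

Fix one $\sigma$ and write $H_j=H_{P_j,\sigma}$. The operator $\operatorname{ad}H_j$ is diagonalizable, and its eigenvalues are integers in a fixed interval $[-w,w]$. Let $U$ be an element of the enveloping algebra of degree at most $l$. Then $U\Mbar_j$ lies in a sum of at most $t(2wl+1)$ eigenspaces of $H_j$. So it is killed by a product of that many factors $H_j-c$.

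We can therefore choose $Q_2,\dots,Q_s$ successively, each $Q_j$ being a product of factors $H_j-c$, such that
\[
Q_jQ_{j-1}\cdots Q_2R\,\Mbar_j=0 .
\]
The product $Q=Q_s\cdots Q_2$ has degree $\ll t^s$. Applying $QR$ to the relation $\sum y_j=0$ gives $Qy_{1,\mu}=0$.

The operator $Q$ acts only on the tensor factor $\Mbar_\sigma$. By Lem \ref{leading term}, its kernel on $\Mbar_{1,\mu}$ has dimension
\[
\ll t^s\,m^{f_\sigma-2}\prod_{\sigma'\neq\sigma}m^{f_{\sigma'}-1}\ll t^sD/m^{d+1}.\qedhere
\]
\end{proof}

\section{Koszul complex and a reduction of cocycles}\label{Koszul}

Put $A=V/M$. For a vertex $P$, let $A_P^0$ be the image of $V_{P,0}$ in $A$, and set
\[
A_P=\{x\in A:\ (\gamma_P-1)x\in A_P^0\},\qquad \Phi_P=A_P/A_P^0,\qquad A_\tau=\sum_{P\in\tau}A_P .
\]
These are $\cO$-modules, and $gA_\tau=A_{g\tau}$ for $g\in\Gamma$.

By Lem \ref{Salem}, $\gamma_P-1$ is invertible on $V/V_{P,0}$. So it is surjective on $A/A^0_P$, with finite kernel $\Phi_P$. Taking its determinant and using Lem \ref{multiplicity}, we get
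\begin{equation}\label{length}
\operatorname{length}_\fq\Phi_P=\sum_{\mu\neq0}\dim V_{P,\mu}\cdot v_\fq(u^\mu-1)\ll\frac{D}{m^d}\sum_{e\geq1}\nu(\fq^e).
\end{equation}

\begin{lem}\label{stabilizers}
Let $i\geq0$.
\begin{enumerate}
\item For a vertex $P$, the map $H^i(\Gamma_P,A)\to H^i(\Gamma_P,A/A_P)$ is zero.
\item If $\dim\tau\geq1$, then $\log|H^i(\Gamma_\tau,A/A_\tau)|\ll D$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\gamma_P-1$ induces an isomorphism $A/A_P\simeq A/A_P^0$ of $\Gamma_P$-modules. Under it, the projection $A\to A/A_P$ factors through $\gamma_P-1:A\to A$. As $\gamma_P$ is central, this map is zero on cohomology. This proves (1).

For (2), choose vertices $P\neq P'$ of $\tau$. Then $T=\langle\gamma_P,\gamma_{P'}\rangle\simeq\ZZ^2$ is central in $\Gamma_\tau$. We have $A/A_\tau=V'/M'$, where $V'=V/\sum_{P''\in\tau}V_{P'',0}$ and $M'$ is an $\cO$-lattice in $V'$.

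A complete $T$-stable flag of $V'$ gives a filtration of $V'/M'$ with quotients $K/\mathfrak a$, for fractional ideals $\mathfrak a$. On each quotient the two generators act by $u^\mu$ and $u^{\mu'}$, with $\mu,\mu'\neq0$. Its $T$-cohomology is computed by the Koszul complex of $(u^\mu-1,u^{\mu'}-1)$. Over $\cO_\fq$, a change of basis turns this pair into $(x,0)$, with $x$ a greatest common divisor. So each cohomology group has order at most the norm of the ideal $(u^\mu-1,u^{\mu'}-1)$. By Lem \ref{multiplicity} and \eqref{count2},
\[
\log|H^i(T,A/A_\tau)|\ll\frac{D}{m^{2d}}\sum\nu(\fq^e)^2\log\Nm\fq\ll D .
\]
The arithmetic group $\Gamma_\tau$ is of type $FP_\infty$, and hence so is $\Gamma_\tau/T$. The Hochschild--Serre spectral sequence now gives (2).
\end{proof}

\begin{prop}\label{reduction}
Let $i\leq r-1$. There is a subgroup of $H^i(\Gamma,A)$ of index $e^{O(D)}$ in which every class is represented by a cocycle with values in $\sum_{P\in S}A_P$.
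\end{prop}

\begin{proof}
Let $\Omega=\Hom_\Gamma(C_\bullet\otimes C_\bullet(Y),A)$. Let $\Omega'\subset\Omega$ consist of the cochains which map $C_\bullet\otimes\tau$ into $A_\tau$ for every $\tau$. It is a subcomplex, since $A_{\tau'}\subset A_\tau$ for $\tau'\subset\tau$.

Filter $\Omega/\Omega'$ by the dimension of $\tau$. In degree $i$, the graded pieces have cohomology
\[
\bigoplus_{\tau\in\Gamma\backslash Y}H^{i-\dim\tau}(\Gamma_\tau,A/A_\tau).
\]
The projection $\pi:C_\bullet\otimes C_\bullet(Y)\to C_\bullet$ and restriction to the vertices give maps
\[
H^i(\Gamma,A)\xrightarrow{\ \pi^*\ }H^i(\Omega/\Omega')\longrightarrow\bigoplus_{P}H^i(\Gamma_P,A/A_P),
\]
where $P$ runs over representatives of the orbits of vertices. The composite is zero by Lem \ref{stabilizers}(1). The kernel of the second map has order $e^{O(D)}$ by Lem \ref{stabilizers}(2). Thus $\ker\pi^*$ has index $e^{O(D)}$.

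Let $z$ be a cocycle whose class lies in $\ker\pi^*$. Then $z\circ\pi$ is cohomologous in $\Omega$ to some $z'\in\Omega'$. With $\phi$ as in \eqref{section}, the chain map $\pi\circ\phi$ lifts the identity of $\ZZ$, so it is homotopic to the inclusion $C_{\leq r-1}\subset C_\bullet$. Hence $z'\circ\phi$ differs from $z$ by a coboundary. In particular it is a cocycle, and by the definition of $S$ its values lie in $\sum_{P\in S}A_P$.
\end{proof}

\section{Torsion cohomology of $\Gamma$}\label{torsion}

Fix $0\leq i\leq r-1$, and let $a$ and $b$ be the ranks of $C_i$ and $C_{i+1}$. The connecting map $H^i(\Gamma,A)\to H^{i+1}(\Gamma,M)_\tors$ is onto.

By summation, an element of $(\bigoplus_{P\in S}A_P)^a$ defines an $i$-cochain with coefficients in $A$. Let $B$ be the submodule of elements for which this cochain is a cocycle, and put $B^0=B\cap(\bigoplus_{P\in S}A^0_P)^a$. We obtain a map
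\[
\beta:B\longrightarrow H^{i+1}(\Gamma,M)_\tors ,
\]
and we set $W=\beta(B)/\beta(B^0)$. This is a subquotient of $(\bigoplus_{P\in S}\Phi_P)^a$.

\begin{lem}\label{reduce to W}
We have $\log|H^{i+1}(\Gamma,M)_\tors|=\log|W|+O(D)$.
\end{lem}

\begin{proof}
By Prop \ref{reduction}, the image of $\beta$ has index $e^{O(D)}$. It remains to bound $\beta(B^0)$.

Put $L=(\bigoplus_{P\in S}M\cap V_{P,0})^a$, and let $\Psi:L\to M^b$ be summation followed by the coboundary. Then $B^0$ is the kernel of $\Psi\otimes\QQ/\ZZ$. It contains the divisible group $\ker\Psi\otimes\QQ/\ZZ$, with quotient $(M^b/\Psi L)_\tors$. The divisible group is killed by $\beta$, whose target is finite. Now apply Lem \ref{zero weight}.
\end{proof}

Consider the tori $gZ_Pg^{-1}$, where $P\in S$ and $g$ is either $1$ or an element of $\Gamma$ occurring in the matrix of $C_{i+1}\to C_i$. List the distinct ones as $Z_{P_1},\dots,Z_{P_s}$. This list does not depend on $m$, and we apply \S\ref{relations} to it.

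Let $t\geq1$ be an integer, and let $e_t(\fq)$ be the number of $e\geq1$ with $\nu(\fq^e)\geq t$.

\begin{lem}\label{generators}
If $\fq$ is large, then $\fq^{e_t(\fq)}W_\fq$ is generated by $\ll t^{s+1}D/m^{d+1}$ elements.
\end{lem}

\begin{proof}
The set
\[
\cN=\{\mu\in\cB:\ v_\fq(u^\mu-1)>e_t(\fq)\}
\]
contains $0$, is symmetric, and has at most $t$ elements. By Lem \ref{large primes}, the $\fq$-primary part $A_\fq$ is the direct sum of its weight spaces for $\omega_P$. The sum of those with weight in $\cN$ is unchanged when $\omega_P$ is replaced by $-\omega_P$. So it depends only on $Z=Z_P$, and we call it $A_Z$.

The $\fq$-part of $A_P$ is the sum, over all $\mu$, of the kernel of $u^\mu-1$ on the weight space of weight $\mu$. Hence
\begin{equation}\label{inclusion}
\fq^{e_t(\fq)}(A_P)_\fq\subset A_{Z_P}.
\end{equation}

Form the abstract direct sum $\widetilde A=\bigoplus_ZA_Z$ over the distinct tori attached to vertices of $Y$. It is a $\Gamma$-module with a summation map to $A_\fq$. It is a sum of modules induced from the normalizers $\Gamma_Z$. By Poincar\'e duality and Shapiro's lemma,
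\[
H^i(\Gamma,\widetilde A)\simeq H_{n-i}(\Gamma,\widetilde A)\simeq\bigoplus_{Z\bmod\Gamma}H_{n-i}(\Gamma_Z,A_Z).
\]
This is zero by Lem \ref{opposite}(4), since $n-i>n-r$.

By \eqref{inclusion}, an element $y\in\fq^{e_t(\fq)}B_\fq$ defines an $i$-cochain $\tilde y$ with coefficients in $\widetilde A$, whose image in $A_\fq$ is a cocycle. The coboundary of $\tilde y$ therefore has its values in
\[
\mathcal R=\ker\Big(\bigoplus_{j=1}^sA_{Z_{P_j}}\longrightarrow A_\fq\Big).
\]
If this coboundary vanishes, then $\tilde y$ is itself a coboundary, and so $\beta(y)=0$. It follows that $\fq^{e_t(\fq)}W_\fq$ is a subquotient of $\mathcal R^b$.

The submodule of $\mathcal R$ killed by $\fq$ is the kernel in Prop \ref{independence}. So $\mathcal R^b$ embeds in $(K_\fq/\cO_\fq)^l$ with $l\ll t^{s+1}D/m^{d+1}$. Every finite subquotient of this module is generated by $l$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro 2}]
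Suppose first that $\fq$ is large. Then $(\Phi_P)_\fq$ is a direct sum of modules $\cO_\fq/(u^\mu-1)$, with multiplicity $\dim V_{P,\mu}$ for each $\mu\neq0$. In particular $W_\fq$ is killed by $\fq^{e(\fq)}$. For finite modules over a discrete valuation ring, the length modulo a given power of $\fq$ does not increase on passing to a subquotient. Together with Lem \ref{generators}, this gives
\[
\operatorname{length}_\fq W\ll\frac{D}{m^d}\sum_{e\leq e_t(\fq)}\nu(\fq^e)+\frac{t^{s+1}D}{m^{d+1}}\,e(\fq).
\]
If $\fq$ is small, \eqref{length} gives
\[
\operatorname{length}_\fq W\ll\frac{D}{m^d}\sum_{e\leq e_t(\fq)}\nu(\fq^e)+\frac{tD}{m^d}\,e(\fq).
\]

Multiply by $\log\Nm\fq$ and sum over all primes. The first terms are bounded by \eqref{count1}. The second terms at large primes are bounded by \eqref{count0} with $t=1$. There are $O(m)$ small primes, and for each of them we use \eqref{exponent}. We obtain
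\[
\log|W|\ll mDt^{-1/d}+t^{s+1}D+tDm^{2-d}.
\]
Take $t=\lceil m^{1/(s+2)}\rceil$. Since $d\geq2$, the right side is $\ll m^{1-\delta}D$ with $\delta=1/(d(s+2))$. By Lem \ref{reduce to W}, this proves the theorem for $1\leq j\leq r$. The group $H^0(\Gamma,M)$ is torsion-free.

Finally, $M^\vee=\Hom_\ZZ(M,\ZZ)$ is an $\cO$-lattice in the dual of $V$. Poincar\'e duality and the universal coefficient theorem give
\[
|H^j(\Gamma,M)_\tors|=|H^{n+1-j}(\Gamma,M^\vee)_\tors| .
\]
This proves the theorem for $j\geq n+1-r$.
\end{proof}

We turn to $\SL_3(\RR)$. For an acyclic representation $\rho$ of $\Gamma$, let
\[
\log T(\rho)=\tfrac12\sum_j(-1)^jj\,\zeta_j'(0)
\]
be the analytic torsion, where $\zeta_j$ is the zeta function of the Laplacian on $j$-forms. It does not depend on the metrics, since $X$ has odd dimension. Let $\lambda$ be a dominant weight which is not self-dual, and let $\tau_m$ be the representation of $\SL_3(\RR)$ of highest weight $m\lambda$. We use three known results.

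\begin{enumerate}
\item If $M\otimes\RR$ is acyclic, the Cheeger--M\"uller theorem (\cite{Mul93}, \cite[\S2]{BV13}) gives
\begin{equation}\label{CM}
\log T(M\otimes_\ZZ\CC)=\sum_j(-1)^{j+1}\log|H^j(\Gamma,M)| .
\end{equation}
\item By \cite[Thm 1.1]{MP13}, there is a constant $c(\lambda)\neq0$, independent of $\Gamma$, such that
\begin{equation}\label{MP asymptotic}
\log T(\tau_m)=c(\lambda)\vol(X)\,m\dim\tau_m+O(\dim\tau_m).
\end{equation}
By duality, $c(\lambda)$ is unchanged when $\lambda$ is replaced by its dual.
\item By \cite[\S5]{MP13}, the Laplacian on $\tau_m$-valued forms, for the admissible metric, equals $\nabla^*\nabla+\mathcal E$. Here $\nabla$ is a metric connection, and $\mathcal E$ is a self-adjoint bundle endomorphism with $\mathcal E\geq\epsilon m^2$ for some $\epsilon>0$ and all large $m$.
\end{enumerate}

\begin{lem}\label{twist}
Let $m$ be large and let $\rho$ be any finite-dimensional unitary representation of $\Gamma$. Then $\tau_m\otimes\rho$ is acyclic, and
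\[
\log T(\tau_m\otimes\rho)=\dim\rho\cdot\log T(\tau_m)+O(\dim\tau_m\dim\rho)
\]
uniformly in $\rho$.
\end{lem}

\begin{proof}
This is the heat kernel argument of \cite{MP13}. Statement (3) remains true after twisting by $\rho$, which gives acyclicity. By (3) and Kato's inequality, the heat kernel for $\tau_m$ on the universal cover has pointwise norm at most $e^{-\epsilon m^2t}p_t(x,y)$, where $p_t$ is the scalar heat kernel.

Write the heat traces for $\tau_m\otimes\rho$ and for $\tau_m^{\oplus\dim\rho}$ as sums over $\gamma\in\Gamma$. The terms with $\gamma=1$ agree, and $|\operatorname{tr}\rho(\gamma)|\leq\dim\rho$. The difference of the two traces is therefore
\[
\ll\dim\tau_m\dim\rho\cdot e^{-\epsilon m^2t}\int_X\sum_{\gamma\neq1}p_t(x,\gamma x)\,dx .
\]
The integral is $O(e^{-\epsilon'/t})$ for some $\epsilon'>0$ and all $t>0$. Integrating against $dt/t$ proves the lemma.
\end{proof}

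\begin{proof}[Proof of Theorem \ref{intro 1}]
We have $M\otimes_\ZZ\CC=\bigoplus_{\iota:K\to\CC}V\otimes_\iota\CC$. For each $\iota$, exactly one $\sigma\in\Sigma$ has $\iota\circ\sigma$ lying over $v_0$. The corresponding summand is $\tau_m\otimes\rho$, where $\lambda$ is $\lambda_\sigma$ or its dual, and $\rho$ factors through the compact factors of $G(F\otimes\RR)$. Each $\sigma$ occurs for $[K:\QQ]/d$ embeddings $\iota$.

By Lem \ref{twist}, the groups $H^j(\Gamma,M)$ are finite for large $m$. The same lemma, with \eqref{CM} and \eqref{MP asymptotic}, gives
\[
\sum_j(-1)^{j+1}\log|H^j(\Gamma,M)|=c\cdot\vol(X)\,m\rk M+O(\rk M).
\]
Here $n=5$, and $r=2$ because $G\simeq\SL_3$ over $E$. So Thm \ref{intro 2} bounds every term with $j\neq3$, and the formula for $H^3$ follows.

Taking all the $\lambda_\sigma$ equal to $\lambda$, we see from this formula that $c(\lambda)\geq0$. As $c(\lambda)\neq0$, we conclude that $c>0$.
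\end{proof}

\begin{rem}
The lattices in \cite{MP14} lie in representations defined over $\QQ$. Let $M$ be a $\Gamma$-stable lattice in an irreducible $\QQ$-representation whose extension to $K$ contains $V_m$. Then $M\otimes\cO$ has a filtration of bounded length whose quotients are lattices in Galois conjugates of $V_m$. When these are acyclic, the orders of the cohomology groups are submultiplicative along the filtration. So Thm \ref{intro 2} holds for such $M$, and Thm \ref{intro 1} follows for them by the same proof.
\end{rem}

\end{document}
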